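\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}

\title{Subpolynomial Greedy Routing on Every Network\\ by Superimposed Shortcuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A network is navigable if a message that is always passed to the contact nearest its target arrives quickly. Kleinberg showed that a lattice becomes navigable when one shortcut per vertex is superimposed on it. For an arbitrary connected graph on $n$ vertices, the best known choice of shortcuts gives greedy routes of length $\tilde O(n^{1/3})$, while the best lower bound is $\exp\{\Omega(\sqrt{\log n})\}$. It has remained open whether some graphs force routes of polynomial length. We show that none does. Every connected graph admits one shortcut per vertex under which greedy routing joins every pair of vertices in $\exp\{O((\log n)^{2/3}(\log\log n)^{1/3})\}$ steps. The greedy rule is not modified, and ties may be broken by any prescribed rule that does not look at the shortcuts. We superimpose several layers of random shortcuts on the graph and require each layer to meet an intersection criterion: the walk must approach its target quickly, and it must stay local while doing so.
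\end{abstract}

\noindent\textbf{Keywords:} Network, small-world property, navigability, greedy routing, superimposed model.

\section{Introduction}

The letter-forwarding experiment of \citet{milgram} revealed two features of social networks. Short chains of acquaintances exist, and people can find them with only local information. The first feature is reproduced by adding random edges to a lattice \citep{ws,nw}. The second was formalized by \citet{k00}. In his model every vertex of a base graph receives one directed shortcut, and a message is routed \emph{greedily}: its holder passes it to the contact that is closest to the target in the base graph. On a grid, a suitable distribution of shortcuts delivers the message in $O(\log^2 n)$ expected steps.

Real networks are not grids, and it is natural to ask what is possible on an arbitrary base graph \citep{k06}. Polylogarithmic routing is achievable under bounded growth \citep{dhls}, bounded doubling dimension \citep{slivkins}, bounded treewidth \citep{f05} and an excluded minor \citep{ag}. It is not achievable in general: \citet{fll} constructed graphs on which every distribution of shortcuts requires $\exp\{\Omega(\sqrt{\log n})\}$ steps. In the other direction, uniformly random shortcuts give $O(\sqrt n)$ steps on every graph, and \citet{fgkll} improved this to $\tilde O(n^{1/3})$. To our knowledge this is still the best bound for greedy routing, so it has been open whether the true worst case is a power of $n$.

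The closest earlier work is that of \citet{fg}, who obtained $2^{(\log n)^{1/2+o(1)}}$ steps on every graph for a \emph{different} routing rule, which declines a shortcut unless it yields sufficient progress. The greedy rule cannot decline. It takes a very long shortcut even to gain two units of distance, and it may land where the work of its previous steps has to be repeated. Adding shortcuts can therefore lengthen a greedy route, although it never lengthens a shortest path.

We resolve the question by showing that $n^{o(1)}$ greedy steps suffice on every graph. Our approach has some resemblance to the treatment of the small-world property by \citet{lsp}. They view a small world as a deterministic graph with a random graph superimposed on it, and they replace a single coefficient by the intersection of two criteria, one on local structure and one on path length. Each criterion is then verified by isolating the layer responsible for it. Our proof proceeds as follows.

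\begin{enumerate}
\item We superimpose $k\approx(\log n/\log\log n)^{1/3}$ \emph{layers} of shortcuts, carried by disjoint sets of vertices. Layer $i$ is designed for balls that are about $n^{1/k}$ times larger than those of layer $i-1$. We analyze it by deleting it and comparing the two walks.

\item We prove an \emph{intersection criterion} by induction on the layers. One half says that the walk makes progress quickly. The other says that it does not stray far. The second half stands in for the monotonicity that greedy routing lacks, since it stops the lower layers from undoing the work of a higher one.

\item We place the shortcuts of a layer in rare \emph{lists} that point to their own members. Once the walk enters a list, its position acts as a memory, and it examines the whole list in one burst. The factor $n^{1/k}$ is then paid once, and not once per layer.
\end{enumerate}

Several ingredients come from elsewhere. The alternative between making progress and reaching a place of smaller volume is in the spirit of \citet{fg}, and the hierarchy of sampling rates resembles that of \citet{tz}. Our partitions use the exponential shifts of \citet{mpx} and \citet{mpvx}. The choice of a good radius is a discrete form of Riesz's rising sun lemma, used in the manner of the variational principle of \citet{ekeland}. We prove everything that we use. All proofs are in Appendix A.

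\section{Greedy routing and the superimposed shortcut model}

Let $G$ be a connected graph on $n$ vertices. The distance $d$ and the closed balls $B(x,r)$ always refer to $G$. For a target $t$, write $f(y)=d(y,t)$. A \emph{tie-breaking rule} $\nu$ specifies, for all $x\ne t$, a neighbor $\nu_t(x)$ of $x$ that is closer to $t$. A \emph{shortcut assignment} gives each vertex $x$ at most one directed shortcut $x\to\sigma(x)$.

From $x$, the \emph{greedy walk} moves to $\sigma(x)$ if $f(\sigma(x))<f(\nu_t(x))$. We call this a \emph{jump}. Otherwise it makes a \emph{local step} to $\nu_t(x)$. (Preferring the shortcut in case of equality would change nothing below.) A sequence of consecutive local steps is a \emph{run}, and every run is a geodesic of $G$. The function $f$ falls by at least one at every step, and after the walk has left $x$ we have $f\le f(\sigma(x))$.

\begin{theorem}\label{main}
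There is a constant $C$ such that the following holds for all large $n$, every connected graph $G$ on $n$ vertices and every tie-breaking rule. With probability at least $1-n^{-10}$, the random shortcut assignment defined below makes the greedy walk from every source to every target take at most
\begin{equation}\label{bound}
\exp\big\{C(\log n)^{2/3}(\log\log n)^{1/3}\big\}
\end{equation}
steps. The distribution of the assignment depends only on $G$.
\end{theorem}

In Kleinberg's model the shortcuts of different vertices are independent. Ours are not, but the theorem holds for all pairs at once, so we may fix one outcome.

\begin{corollary}\label{cor}
Let ties between neighbors in $G$ be broken by a prescribed rule $\nu$, or by a random rule that is independent of the shortcuts. Then there is a deterministic shortcut assignment, and hence a model with independent shortcuts, under which the expected number of greedy steps between any two vertices is $n^{o(1)}$. It exceeds \eqref{bound} by at most one.
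\end{corollary}

We use the following parameters:
\begin{gather*}
L=\lceil 100\log n\rceil,\quad k=\big\lceil(\log n/\log\log n)^{1/3}\big\rceil,\quad M=\lceil n^{1/k}\rceil,\quad \gamma=L^{-20},\quad \Lambda=L^9,\\
m=2L^3M,\quad w=mL^3,\quad W=5wL,\quad Z=WL^5,\quad v_i=L^3M^i\quad(0\le i\le k).
\end{gather*}
For large $n$ we have $2\le k\le L/10$, $\gamma^{-(k+4)}\le M$ and $M^{k-1}\le n\le v_k$. Since $Z$ is at most \eqref{bound} for a suitable $C$, we assume from now on that the diameter of $G$ exceeds $Z$. The time scales are $\tau_1=2Z$ and, for $2\le i\le k$,
\[
S_i=\gamma^{-(k+2)}\tau_{i-1},\qquad T_i=L^{10}S_i,\qquad \tau_i=\gamma^{-(k+3)}\tau_{i-1}.
\]

\subsection{Cells and regions}

\begin{proposition}\label{partition}
For every $s\ge1$ there is a partition $\cP_s$ of the vertices such that
\begin{enumerate}
\item each part has a vertex $c$, its center, for which the part contains $B(c,sL)$ and is contained in $B(c,5sL)$, and
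\item every ball of radius $s$ meets at most $L$ parts.
\end{enumerate}
\end{proposition}

Fix such partitions. The parts of $\cP_w$ are called \emph{cells}, and from now on \emph{center} means the center of a cell. Thus the cell of $c$ contains $B(c,wL)$ and lies in $B(c,W)$.

Let $r_i(x)$ be the distance from $x$ to its $(v_i+1)$th nearest center, with $r_i(x)=n$ if there are at most $v_i$ centers. For $1\le i\le k$, define
\[
g_i(x)=\max\{Z,\ \gamma^{k+1}r_i(x)\},\qquad \rho_i(x)=\gamma^{-i}g_i(x).
\]
Here $g_i(x)$ is the progress that we will ask of the first $i$ layers, and $\rho_i(x)$ is the scale of the shortcuts of layer $i$ near $x$. Since $r_i$ is $1$-Lipschitz, $g_i$ is $\gamma^{k+1}$-Lipschitz and $\rho_i$ is $\gamma$-Lipschitz. Also $\rho_{i-1}\le\gamma\rho_i$ and $r_k\equiv n$.

A \emph{region of level $i$} is a power of two $s$ together with a part $Q\in\cP_s$ that contains a vertex $z$ with $g_i(z)>Z$ and $s\le\rho_i(z)<2s$. We denote the region by $Q$, and write $s_Q=s$ and $Q^+=\{y:d(y,Q)\le s_Q\}$. Every center $c$ with $g_i(c)>Z$ lies in a region of level $i$. We fix one and call it the \emph{home} $H_i(c)$ of $c$ and of its cell.

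\begin{proposition}\label{geometry}
Let $Q$ be a region of level $i$, and put $r_*=4WL^3$.
\begin{enumerate}
\item We have $s_Q\ge W$, and $Q^+$ has diameter at most $11Ls_Q$ and contains at most $v_i$ centers.
\item If $d(y,Q^+)\le W$, then $s_Q/2\le\rho_i(y)\le 3s_Q$.
\item Every vertex lies in $R^+$ for at most $3L$ regions $R$ of level $i$.
\item Every ball of radius $r_*$ contains more than $v_0$ centers.
\end{enumerate}
\end{proposition}

\subsection{The layers of shortcuts}

All the random choices below are independent.

\begin{enumerate}
\item \emph{Lists.} For each level $i$, every center $c$ chooses a uniform label $b_i(c)\in\{1,\dots,M^{i-1}\}$. It also chooses $Q_i(c)$ uniformly from the regions $Q$ of level $i$ with $c\in Q^+$, if there are any. A \emph{list} of level $i$ is a pair $\ell=(Q,b)$ of a region and a label. Its \emph{members} are the centers with $(Q_i(c),b_i(c))=\ell$, numbered $1,2,\dots$ in a fixed order.

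\item \emph{Switches and radii.} A list $\ell=(Q,b)$ of level $i\ge2$ is \emph{on} with probability $\theta_i=wL^4/T_i$, and has a \emph{radius} $u_\ell$ uniform on $\{0,\dots,s_Q-1\}$. Every list of level $1$ is on and has radius $s_Q$. A member $c$ is \emph{live} if $\ell$ is on and $d(c,Q)\le u_\ell$.

\item \emph{Levels and slots.} For $0\le j<2k$, ring $j$ of a center $c$ consists of the vertices $y$ with $jw\le d(y,c)<(j+1)w$. Rings $2(k-i)$ and $2(k-i)+1$ are the \emph{inner} and \emph{outer} rings of level $i$, and their vertices have level $i$. So the highest level is nearest to the center. A vertex in no ring is \emph{plain}, and it chooses its level uniformly from $\{1,\dots,k\}$. Every vertex chooses a uniform \emph{slot} in $\{1,\dots,m\}$.

\item \emph{Shortcuts.} Let $y$ be a vertex of level $i$ in the cell of $c$. If $y$ is in the inner ring, it \emph{serves} the list $(Q_i(c),b_i(c))$. Otherwise it serves the \emph{home list} $(H_i(c),b_i(c))$. Suppose that this list is defined, and that its member numbered by the slot of $y$ exists and is live. Then $\sigma(y)$ is that member. In all other cases $y$ has no shortcut.
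\end{enumerate}

The shortcuts leaving vertices of level $i$ form layer $i$. We write $\cW_i$ for the greedy walk that uses only layers $1,\dots,i$. Then $\cW_0$ is a run, $\cW_k$ is the actual walk, and $\cW_i$ agrees with $\cW_{i-1}$ until it first takes a shortcut of level $i$.

\section{The intersection criterion and the routing guarantee}

The \emph{$i$-leg} from $x$ is the initial part of $\cW_i$, started at $x$, that ends on first reaching either $t$ or a vertex with $f\le f(x)-g_i(x)$. The \emph{criterion at level $i$} is that, for all $x$ and $t$,
\begin{equation}\label{criterion}
\{\text{the $i$-leg has at most $\tau_i$ steps}\}\ \cap\ \{\text{the $i$-leg stays in }B(x,\Lambda\rho_i(x))\}
\end{equation}
holds. We call the two halves \emph{speed} and \emph{locality}. Table \ref{tab} indicates why they are in tension.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Shortcuts of level $i$ & Speed & Locality\\ \hline
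None & May fail & Holds\\
Offered by every vertex & May fail & May fail\\
Offered in rare bursts, within one list & Holds & Holds\\ \hline
\end{tabular}
\caption{Informal guide to the criterion for $i\ge2$.}\label{tab}
\end{table}

\begin{theorem}\label{induction}
With probability at least $1-n^{-10}$, the criterion holds at every level $1\le i\le k$.
\end{theorem}

Since $g_k\ge\gamma^{k+1}n$, at most $\gamma^{-(k+1)}$ legs of level $k$ reach the target, and Theorem \ref{main} follows. The rest of this section gives the steps that lead to Theorem \ref{induction}.

\subsection{Relating the walk to a single layer}

Suppose that $\cW_i$ takes a shortcut of level $i$ from a vertex serving $\ell$. It lands on a live member of $\ell$ and runs outward through the rings of higher levels, which carry no shortcuts of $\cW_i$. It then enters the inner ring of level $i$, which again serves $\ell$. There it either jumps to another live member and repeats this, or crosses the whole ring. A \emph{burst on $\ell$} is the part of the walk from the first jump until it reaches an outer ring of level $i$, or reaches $t$.

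We say that the walk \emph{clears} $\ell=(Q,b)$ at $y$ if $\ell$ is on, $d(y,Q)\le u_\ell+2W$, and $f(y)\le f(c)$ for every live member $c$. A list that has been cleared is never used again.

A stretch of the walk \emph{scans} a cell at level $i$ if it steps out of a set of level-$i$ vertices of that cell which avoid the inner ring and carry all $m$ slots. If these steps are local steps of $\cW_i$ and the home list is on, then $\cW_i$ clears the home list immediately after the last of them.

\begin{proposition}\label{basic}
With probability at least $1-n^{-20}$, the following hold for all levels $i$, starting points and targets.
\begin{enumerate}
\item Every list has at most $m$ members. If $Q$ is a region of level $i$ and a ball contained in $Q^+$ has more than $v_{i-1}$ centers, then the ball contains a member of $(Q,b)$ for every label $b$.
\item A burst of $\cW_i$ on $\ell$ that starts at $y$ has at most $wL^2$ steps and stays within $24L\rho_i(y)$ of $y$. Unless it reaches $t$, it has at least $w$ steps and clears $\ell$ at its end.
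\item Any $2wL$ consecutive steps of $\cW_{i-1}$ scan some cell at level $i$. The level-$i$ vertices visited in any $T\ge w$ consecutive steps of $\cW_{i-1}$ serve at most $8LT/w$ lists.
\end{enumerate}
\end{proposition}

\subsection{Locality}

Locality at level $i$ needs only the criterion one level down and a bound on the number of bursts.

\begin{proposition}\label{locality}
Assume the conclusions of Proposition \ref{basic} and, if $i\ge2$, the criterion at level $i-1$. Then any initial part of the $i$-leg from $x$ in which at most $L^7$ bursts of level $i$ begin stays in $B(x,\Lambda\rho_i(x))$.
\end{proposition}

\subsection{Speed}

Fix $i\ge2$, $x$ and $t$, and write
\[
h=f(x),\qquad g=g_i(x),\qquad \rho=\rho_i(x),\qquad K=\Lambda\gamma^{1-i}.
\]
By the criterion at level $i-1$, an $(i-1)$-leg that does not reach $t$ moves at most $K$ times as far as it lowers $f$. For a list $\ell=(Q,b)$ of level $i$ and integers $0\le u\le s_Q$, define
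\[
F_\ell(u)=\max\Big\{h-g,\ \min\big(\{h\}\cup\{f(c): c\text{ a member of }\ell,\ d(c,Q)\le u\}\big)\Big\}.
\]
If $s_Q\ge\rho/6$, we call a radius $u$ \emph{good} for $\ell$ when
\begin{equation}\label{good}
u+2Kg\le s_Q\qquad\text{and}\qquad F_\ell(u')\ge F_\ell(u)-\frac{u'-u}{8K}\quad\text{for all }u\le u'\le s_Q .
\end{equation}
If $s_Q<\rho/6$, every radius is called good. Goodness depends on $x$, $t$ and the members of $\ell$, and not on any switch or radius.

After clearing a list of good radius, the lower layers cannot drift sideways fast enough to meet another member. The walk is then surrounded by balls with few centers, and on such balls the lower layers are efficient.

\begin{proposition}\label{escape}
\begin{enumerate}
\item For every list of level $i$, at most a fraction $L^{-10}$ of the radii are not good.
\item Assume the conclusions of Proposition \ref{basic} and the criterion at level $i-1$. Suppose that during the $i$-leg from $x$ the walk clears a list $(Q,b)$ with $s_Q\ge\rho/6$ and a good radius. If it takes no shortcut of level $i$ in the next $S_i$ steps, then the leg ends within those steps.
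\end{enumerate}
\end{proposition}

It remains to show that such an undisturbed stretch comes soon. We divide $\cW_i$, started at $x$, into \emph{rounds}. If a shortcut of level $i$ is taken in the first $T_i$ steps of a round, the round ends with the resulting burst. We call the round \emph{short} if this shortcut is taken in its first $S_i$ steps. If no such shortcut is taken, the round ends after $T_i$ steps and is called \emph{quiet}.

\begin{proposition}\label{rounds}
Outside an event of probability at most $n^{-20}$, the conclusions of Proposition \ref{basic} imply the following for all $i\ge2$, $x$ and $t$.
\begin{enumerate}
\item Suppose that $\cW_{i-1}$, started at any vertex, makes $T_i/2$ steps and meets only cells that have a home of level $i$. Then in these steps it scans a cell whose home list is on and has a good radius.
\item Suppose that the first $L$ rounds from $x$ are completed without reaching $t$ and that none is quiet. Then, for some $j<L$, the list used in round $j$ has a good radius and round $j+1$ is not short.
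\end{enumerate}
\end{proposition}

\noindent\textbf{Remark:} The two halves of \eqref{criterion} support each other. Locality at level $i-1$ gives the ratio $K$ that Proposition \ref{escape} needs, and speed at level $i-1$ makes the stretch $S_i$ long enough. Proposition \ref{rounds} supplies such a stretch within $L$ bursts, which gives speed at level $i$. The same bound on the number of bursts gives locality at level $i$. Each level multiplies the time by $L^{O(k)}$, and the factor $M$ enters only through $\tau_1$. The total is $ML^{O(k^2)}$, and our choice of $k$ balances the two factors.

\section{Limitations and Conclusions}

One shortcut per vertex is enough to make greedy routing take $n^{o(1)}$ steps on every connected graph. With the lower bound of \citet{fll}, the optimal worst-case routing time now lies between $\exp\{\Omega((\log n)^{1/2})\}$ and $\exp\{(\log n)^{2/3+o(1)}\}$.

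We do not determine the correct power of $\log n$, and our bound for the greedy rule is larger than the one that \citet{fg} obtain for their modified rule. The loss comes from the ratio $K$, which grows geometrically with the level. Our guarantee also requires ties to be broken without knowledge of the shortcuts, and the deterministic assignment in Corollary \ref{cor} may depend on the rule. Finally, the constants are far too large for the construction to be informative in simulations, and we do not propose it as a model of how social ties form.

\begin{thebibliography}{99}
\bibitem[Abraham and Gavoille(2006)]{ag} I. Abraham and C. Gavoille. Object location using path separators. \emph{Proc. PODC}, 2006.
\bibitem[Duchon et al.(2006)]{dhls} P. Duchon, N. Hanusse, E. Lebhar and N. Schabanel. Could any graph be turned into a small-world? \emph{Theoret. Comput. Sci.} 355, 2006.
\bibitem[Ekeland(1974)]{ekeland} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47, 1974.
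\bibitem[Fraigniaud(2005)]{f05} P. Fraigniaud. Greedy routing in tree-decomposed graphs. \emph{Proc. ESA}, 2005.
\bibitem[Fraigniaud et al.(2009)]{fgkll} P. Fraigniaud, C. Gavoille, A. Kosowski, E. Lebhar and Z. Lotker. Universal augmentation schemes for network navigability. \emph{Theoret. Comput. Sci.} 410, 2009.
\bibitem[Fraigniaud and Giakkoupis(2010)]{fg} P. Fraigniaud and G. Giakkoupis. On the searchability of small-world networks with arbitrary underlying structure. \emph{Proc. STOC}, 2010.
\bibitem[Fraigniaud et al.(2010)]{fll} P. Fraigniaud, E. Lebhar and Z. Lotker. A lower bound for network navigability. \emph{SIAM J. Discrete Math.} 24, 2010.
\bibitem[Kleinberg(2000)]{k00} J. Kleinberg. The small-world phenomenon: an algorithmic perspective. \emph{Proc. STOC}, 2000.
\bibitem[Kleinberg(2006)]{k06} J. Kleinberg. Complex networks and decentralized search algorithms. \emph{Proc. International Congress of Mathematicians}, 2006.
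\bibitem[Lovekar et al.(2021)]{lsp} K. Lovekar, S. Sengupta and S. Paul. Testing for the network small-world property. arXiv:2103.08035, 2021.
\bibitem[Milgram(1967)]{milgram} S. Milgram. The small world problem. \emph{Psychology Today}, 1967.
\bibitem[Miller et al.(2013)]{mpx} G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. \emph{Proc. SPAA}, 2013.
\bibitem[Miller et al.(2015)]{mpvx} G. L. Miller, R. Peng, A. Vladu and S. C. Xu. Improved parallel algorithms for spanners and hopsets. \emph{Proc. SPAA}, 2015.
\bibitem[Newman and Watts(1999)]{nw} M. E. J. Newman and D. J. Watts. Scaling and percolation in the small-world network model. \emph{Phys. Rev. E} 60, 1999.
\bibitem[Slivkins(2007)]{slivkins} A. Slivkins. Distance estimation and object location via rings of neighbors. \emph{Distrib. Comput.} 19, 2007.
\bibitem[Thorup and Zwick(2006)]{tz} M. Thorup and U. Zwick. Spanners and emulators with sublinear distance errors. \emph{Proc. SODA}, 2006.
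\bibitem[Watts and Strogatz(1998)]{ws} D. J. Watts and S. H. Strogatz. Collective dynamics of `small-world' networks. \emph{Nature} 393, 1998.
\end{thebibliography}

\section{Appendix A: Proofs}

Throughout, $n$ is sufficiently large.

\subsection{Proof of Proposition \ref{partition}}

Take a maximal set of vertices at pairwise distances greater than $4sL$. Give each of its points $c$ an independent exponential variable $\xi_c$ of mean $s$. Assign each vertex $y$ to the point $c$ that minimizes $X_c(y)=d(y,c)-\xi_c$.

With probability at least $1-ne^{-L}$, every $\xi_c$ is less than $sL$. Every vertex is within $4sL$ of a chosen point, so it is then assigned to a point within $5sL$. A vertex within $sL$ of $c$ is more than $3sL$ from every other chosen point, so it is assigned to $c$. This gives part 1.

If the part of $c$ meets $B(y,s)$, then $X_c(y)\le\min_{c'}X_{c'}(y)+2s$. For more than $L$ parts to meet the ball, the $L+1$ smallest values $X_c(y)$ must therefore lie in an interval of length $2s$. Condition on which points give the $L$ smallest values, and on all the other values. By the memoryless property, the amounts by which these $L$ values fall below the next one are independent, and each is an exponential variable of mean $s$ plus a nonnegative constant. All of them are at most $2s$ with probability at most $(1-e^{-2})^L\le e^{-L/8}$. Since $ne^{-L}+ne^{-L/8}<1$, a suitable partition exists. \qed

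\subsection{Proof of Proposition \ref{geometry}}

Let $s=s_Q$, and let $z\in Q$ be as in the definition of a region. Then $s>\rho_i(z)/2>Z/2\ge W$, and $Q^+$ has diameter at most $10Ls+2s\le 11Ls$. Since $g_i(z)>Z$,
\[
11Ls\le 11L\gamma^{k+1-i}r_i(z)<r_i(z).
\]
At most $v_i$ centers are at distance less than $r_i(z)$ from $z$, which proves part 1.

If $d(y,Q^+)\le W$, then $d(y,z)\le12Ls$, so $|\rho_i(y)-\rho_i(z)|\le12L\gamma s\le s/2$. This proves part 2. It follows that at most three powers of two occur as $s_R$ among the regions with $y\in R^+$. For each such value $s$, the ball $B(y,s)$ meets at most $L$ parts of $\cP_s$. This proves part 3.

Since the diameter exceeds $Z\ge 2r_*$, every vertex is an end of a geodesic of length $r_*-W$. A cell contains at most $2W+1$ vertices of a geodesic, so this one meets more than $L^3=v_0$ cells. Their centers are within $r_*$ of its first vertex. This proves part 4. \qed

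\subsection{Proof of Proposition \ref{basic}}

We first record a property of the levels and slots alone:
\begin{quote}
(E) Any $w$ consecutive vertices of a run carry all $m$ slots. If a run has at least $w/L$ plain vertices in one cell, then these carry all $km$ pairs of a level and a slot.
\end{quote}
A run is determined by its first vertex, its target and its length. Each of the sets above misses a given slot or pair with probability at most $\exp\{-w/(kmL)\}\le e^{-L}$. So (E) fails with probability at most $2n^5e^{-L}$.

\textbf{Proof of Part 1:} There are at most $n^3$ lists of each level. By Proposition \ref{geometry}, the size of a list of level $i$ is a sum of independent indicators with mean at most $v_i/M^{i-1}=m/2$. It exceeds $m$ with probability at most $e^{-m/6}$.

Each center in $Q^+$ is a member of $(Q,b)$ with probability at least $1/(3LM^{i-1})$, independently of the others. A fixed set of more than $v_{i-1}=L^3M^{i-1}$ such centers contains no member with probability at most $e^{-L^2/3}$. A union bound over the lists and the at most $n^2$ balls finishes the proof.

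\textbf{Proof of Part 2:} Condition on the members, and suppose that all lists have at most $m$ of them. Fix a list, one of its at most $n+1$ possible live sets, a live member at which a burst lands, and a target. The rest of the burst is determined by the slots of the inner-ring vertices that it visits. These vertices are distinct, because $f$ decreases.

Let $N$ be the number of live members that are closer to $t$ than the most recent landing point. Given that the walk jumps from a vertex $y$, it lands on a uniformly random one of the live members $c$ with $f(c)<f(y)-1$. So each jump at least halves $N$ with conditional probability at least $1/2$, and no jump increases $N$. A jump requires $N\ge1$, so there are at most $2\log n$ halvings. Hence $L$ further jumps occur with probability at most
\[
P\big(\mathrm{Bin}(L,1/2)\le 2\log n\big)\le e^{-0.46L}\le n^{-46}.
\]
There are at most $n^7$ choices to be covered by a union bound. Each jump is followed by at most $2kw$ local steps of the burst, so every burst has at most $(L+1)(2kw+1)\le wL^2$ steps.

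All vertices of a burst on $(Q,b)$, including its first vertex $y$, are within $W$ of $Q^+$. By Proposition \ref{geometry}, they are within $12Ls_Q\le24L\rho_i(y)$ of $y$. If the burst does not reach $t$, it ends by crossing an inner ring, which takes $w$ local steps. By (E), every live member is offered during this crossing, so afterwards $f$ is at most its value at every live member. The last vertex is within $W$ of a live member. Thus the list is cleared.

\textbf{Proof of Part 3:} After a jump, $\cW_{i-1}$ is at a center. It then runs through all the rings of levels $k,\dots,i$, since they carry none of its shortcuts. So if one of the first $wL$ steps is a jump, the next $2kw$ steps cross an outer ring of level $i$. By (E), they scan the cell.

Otherwise the first $wL$ steps form a run. If its first $w$ vertices are plain, then they meet at most $L$ cells, so at least $w/L$ of them lie in one cell. If not, one of them is within $2kw$ of a center $c$. The vertices visited between $4kw$ and $(4k+1)w$ steps later are then at distance at least $2kw$ and at most $(6k+1)w\le wL$ from $c$. They are therefore plain vertices of the cell of $c$. In both cases (E) gives a scan.

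Consecutive jumps of $\cW_{i-1}$ are more than $w$ steps apart. Hence the vertices visited in $T$ steps lie on at most $T/w+2$ runs, which can be cut into at most $4T/w$ pieces of length at most $w$. Each piece meets at most $L$ cells, and the level-$i$ vertices of a cell serve at most two lists. This gives the bound $8LT/w$. \qed

\subsection{Proof of Proposition \ref{locality}}

Write $g=g_i(x)$ and $\rho=\rho_i(x)$. On $B(x,\Lambda\rho)$ we have $\rho_i\le(1+\Lambda\gamma)\rho\le2\rho$. We cut the walk into pieces and bound the distance that each piece moves from its first vertex, assuming that this vertex is in the ball. The bounds sum to at most $\Lambda\rho$, so the assumption holds by induction along the walk.

By Proposition \ref{basic}, the bursts contribute at most $L^7\cdot48L\rho\le\Lambda\rho/2$. If $i=1$, all remaining steps are local. There are at most $g+1\le\rho$ of them, and we are done.

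Let $i\ge2$. The remaining steps form at most $L^7+1$ stretches of $\cW_{i-1}$. Cut each stretch into consecutive $(i-1)$-legs, the last of which may be incomplete. A piece starting at $y$ moves at most
\[
\Lambda\rho_{i-1}(y)=\Lambda\gamma^{1-i}g_{i-1}(y)\le\Lambda\gamma\rho_i(y).
\]
So the last pieces of the stretches contribute at most $2(L^7+1)\Lambda\gamma\rho$ in total.

Every other piece ends before the $i$-leg does, and lowers $f$ by at least $g_{i-1}(y)$. The sum of $g_{i-1}(y)$ over these pieces is therefore less than $g$, and they contribute at most $\Lambda\gamma^{1-i}g=\Lambda\gamma\rho$. Since $(2L^7+3)\gamma\le1/2$, the total is at most $\Lambda\rho$. \qed

\subsection{Proof of Proposition \ref{escape}}

\textbf{Proof of Part 1:} We may assume that $s=s_Q\ge\rho/6$. At most $2Kg$ radii violate the first condition in \eqref{good}. For the second condition, take the smallest violating radius $u$ and a witness $u'>u$. Remove the interval $[u,u')$, and repeat from $u'$. The removed intervals are disjoint and cover all violating radii. Across each of them, the nonincreasing function $F_\ell$ falls by more than $1/(8K)$ times the length of the interval. Its total fall is at most $g$, so the total length is at most $8Kg$. Hence the number of radii that are not good is at most
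\[
10Kg=10\Lambda\gamma\rho\le60\Lambda\gamma s\le L^{-10}s .
\]

\textbf{Proof of Part 2:} Let the list $\ell=(Q,b)$, of radius $u$, be cleared at $y_0$. Suppose that the leg does not end within the next $S_i$ steps, so that $f>h-g$ throughout them. Since $f(y_0)\le h$ and $\ell$ is cleared,
\begin{equation}\label{start}
f(y_0)\le F_\ell(u),\qquad d(y_0,Q)\le u+2W .
\end{equation}
These $S_i$ steps follow $\cW_{i-1}$. By speed at level $i-1$, they contain $I=\gamma^{-(k+2)}$ consecutive complete $(i-1)$-legs. Let these end at $y_1,\dots,y_I$, and put $D_j=f(y_0)-f(y_j)$. Then $Z\le D_j<g$, and locality at level $i-1$ gives $d(y_j,y_0)\le KD_j$.

Consider the ball $B=B(y_j,D_j/4)$. Each of its vertices is at distance at most
\[
u+2W+KD_j+D_j/4\le u+2KD_j
\]
from $Q$. Put $u'=u+\lfloor 2KD_j\rfloor$. By \eqref{good} we have $u'\le s_Q$, so $B\subset Q^+$. If $B$ contained a member of $\ell$, then \eqref{start} and $f(y_j)>h-g$ would give
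\[
F_\ell(u')\le f(y_j)+\frac{D_j}4=f(y_0)-\frac{3D_j}4\le F_\ell(u)-\frac{3D_j}4 .
\]
This contradicts \eqref{good}, which gives $F_\ell(u')\ge F_\ell(u)-D_j/4$.

Thus $B$ has no member of $\ell$. By Proposition \ref{basic} it has at most $v_{i-1}$ centers, so $r_{i-1}(y_j)\ge D_j/4$. Consequently
\[
D_{j+1}\ge D_j+g_{i-1}(y_j)\ge\big(1+\gamma^{k+1}/4\big)D_j .
\]
Iterating gives $D_I\ge\exp\{(I-1)\gamma^{k+1}/8\}>n$, which is impossible. \qed

\subsection{Proof of Proposition \ref{rounds}}

Fix $i$, $x$ and $t$. Condition on the levels and slots of all vertices, assuming (E), and on all choices made for the lists of levels below $i$. This determines $\cW_{i-1}$ from every starting point, and part 3 of Proposition \ref{basic} holds for it.

\textbf{Proof of Part 1:} Fix the starting point, and put $P=T_i/(wL^2)$. Then $\theta_i=L^2/P$ and
\[
L^{10}\le P\le\tau_i/w=10L^6\gamma^{-(k+3)(i-1)}\le M^{i-1}/2 .
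\]
Divide the $T_i/2$ steps into windows of $2wL$ steps. Each window scans a cell. A cell has diameter at most $10wL$ and $f$ falls at every step, so a cell is visited in at most seven windows. Hence at least $P$ distinct cells are scanned.

Reveal the labels $b_i$ of the first $P$ of them in turn. Each differs from all the earlier ones with conditional probability at least $1/2$. So, except with probability $e^{-P/16}$, these cells have at least $P/4$ distinct home lists.

Now condition on all the choices $Q_i(c)$ and $b_i(c)$, which determine the good radii. By part 1 of Proposition \ref{escape}, each of these lists is on and has a good radius with probability at least $\theta_i/2$, independently of the others. None does with probability at most $e^{-L^2/8}$. A union bound over $i$, $x$, $t$ and the starting point completes the proof.

\textbf{Proof of Part 2:} Condition also on all the $Q_i(c)$ and $b_i(c)$, so that only the switches and radii of level $i$ are random. Suppose that the statement fails. Let $\ell_j$ be the list used in round $j$, let $x_j$ be the last vertex of that round, and put $x_0=x$. The lists $\ell_1,\dots,\ell_L$ are on. They are distinct, because each is cleared by its burst. For every $j<L$, either the radius of $\ell_j$ is not good or round $j+1$ is short. Fix one of the $2^{L-1}$ ways to choose an alternative for each $j$.

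The vertex $x_j$ is a function of $x_{j-1}$, $\ell_j$ and $u_{\ell_j}$ alone. Indeed, we follow $\cW_{i-1}$ from $x_{j-1}$ to the first vertex at which a shortcut of $\ell_j$ would be taken, and then follow the burst, which involves no other list. Given $x_{j-1}$, there are at most $8LT_i/w$ candidates for $\ell_j$. If round $j$ is required to be short, there are at most $8LS_i/w=L^{-10}\cdot8LT_i/w$.

Each candidate other than $\ell_1,\dots,\ell_{j-1}$ is on with probability $\theta_i$. Its radius is not good with probability at most $L^{-10}$. Both variables are independent of those of the earlier lists. We sum over the candidates and average over their radii, for $j=L,L-1,\dots,1$ in turn. Each round contributes a factor of at most $8L\theta_iT_i/w=8L^5$, and each of the $L-1$ chosen alternatives contributes a further factor $L^{-10}$. The probability of failure is therefore at most
\[
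2^{L-1}(8L^5)^L L^{-10(L-1)}\le L^{10}(16L^{-5})^L .
\]
This is smaller than any fixed power of $1/n$, and a union bound over $i$, $x$ and $t$ completes the proof. \qed

\subsection{Proof of Theorem \ref{induction}}

The conclusions of Propositions \ref{basic} and \ref{rounds} hold together with probability at least $1-n^{-10}$. We assume them and argue by induction on $i$. Fix $x$ and $t$, and write $g=g_i(x)$ and $\rho=\rho_i(x)$. By Proposition \ref{locality}, it suffices to show that the $i$-leg ends within $\tau_i$ steps and that at most $L^7$ bursts of level $i$ begin in it.

\textbf{Case 1: $g\le2Z$.} The leg has at most $2Z\le\tau_i$ steps. Every burst except possibly the last has at least $w$ steps, so at most $2Z/w+1=10L^6+1\le L^7$ bursts begin.

In the remaining cases $g>2Z$. If $d(y,x)\le\Lambda\rho+W$, then
\[
|g_i(y)-g|\le2\Lambda\gamma^{k+1}\rho\le g/2,
\]
so $g_i(y)>Z$ and $\rho_i(y)\ge\rho/2$. Propositions \ref{locality} and \ref{geometry} now give the following.
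\begin{quote}
$(*)$ As long as the leg has not ended and at most $L^7$ bursts have begun, every cell that it meets has a home, and every list $(Q,b)$ of level $i$ served in such a cell by a visited vertex has $s_Q\ge\rho/6$.
\end{quote}

\textbf{Case 2: $g>2Z$ and $i=1$.} All lists of level $1$ are on, and all their members are live. We claim that within $3wL^2$ steps and two bursts, either the leg ends or the walk clears the home list of a cell that it has visited.

If there is no jump in the first $2wL$ steps, then the walk scans a cell and the claim holds. Otherwise a burst occurs, and it ends at the first vertex of an outer ring. The walk then either crosses this ring and scans the cell, or starts a burst on the home list. In both cases the home list is cleared, which proves the claim.

Let $(Q,1)$ be this list, and let $y$ be a visited vertex of the cell that serves it. Let $y^*$ be the end of the run of length $\min\{\lceil2g\rceil,f(y)\}$ from $y$. The center of the cell lies in $Q$, so every vertex of $B(y^*,r_*)$ is at distance at most
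\[
W+2g+1+r_*\le3g\le\rho/6\le s_Q
\]
from $Q$. By Propositions \ref{geometry} and \ref{basic}, this ball contains a member of $(Q,1)$. Once the list is cleared we therefore have
\[
f\le\max\{f(x)-2g,\,0\}+r_* .
\]
Since $r_*\le g$, either the leg has ended or $f\le r_*$. In the second event it ends within $r_*$ further steps, in which at most $r_*/w+1=20L^4+1$ bursts begin. Altogether there are at most $3wL^2+r_*\le\tau_1$ steps and fewer than $L^7$ bursts.

\textbf{Case 3: $g>2Z$ and $i\ge2$.} Follow the rounds from $x$ until a quiet round is completed or $L$ rounds are completed. This involves at most $L$ bursts and at most $L(T_i+wL^2)\le\tau_i$ steps. Suppose that the leg has not ended by then, so that $(*)$ applies throughout.

If the last round is quiet, it follows $\cW_{i-1}$. By part 1 of Proposition \ref{rounds}, in its first half it scans a cell whose home list is on and has a good radius. The walk clears this list, and then makes at least $T_i/2\ge S_i$ steps without a shortcut of level $i$.

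If no round is quiet, part 2 of Proposition \ref{rounds} gives a round whose burst clears a list of good radius and whose successor is not short. Again $S_i$ steps follow without a shortcut of level $i$.

In both cases the list has $s_Q\ge\rho/6$ by $(*)$. Proposition \ref{escape} then shows that the leg has ended, which is a contradiction. This completes the induction. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Assume the criterion at level $k$. Every $k$-leg either reaches $t$ or lowers $f$ by at least $\gamma^{k+1}n$. Since $\tau_1=20L^{12}M$, the number of steps of the greedy walk is at most
\[
\gamma^{-(k+1)}\tau_k=20L^{12}M\gamma^{-(k^2+3k-2)}\le M\,L^{20k(k+3)} .
\]
The logarithm of the right side is
\[
O\Big(\frac{\log n}{k}+k^2\log\log n\Big)=O\big((\log n)^{2/3}(\log\log n)^{1/3}\big).
\]
The construction in Section 2 does not refer to $\nu$. This proves Theorem \ref{main}.

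For the corollary, average the conclusion of the theorem over $\nu$. Some deterministic assignment then satisfies \eqref{bound} for all pairs, except on a set of rules of probability at most $n^{-10}$. The greedy walk never takes more than $n$ steps, so its expected length exceeds \eqref{bound} by at most $n^{-9}$. A deterministic assignment is a model with independent shortcuts whose distributions are point masses, where a vertex without a shortcut points to itself. \qed

\end{document}
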